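\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\rU}{\mathrm U}
\newcommand{\Hom}{\mathrm{Hom}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
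\newtheorem{fact}[theorem]{Fact}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Unitary branching laws]{Unitary Branching Laws for $p$-adic Unitary Groups: Exponents up to One Half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the direct integral decomposition of the restriction from $\rU(n+1)$ to $\rU(n)$, over a $p$-adic field, of every irreducible unitary representation whose Langlands exponents are at most $1/2$. This includes the non-tempered L-packets of Saito--Kurokawa type in all ranks, for which the spectral measure is the Plancherel measure of a smaller unitary group. As an application, we decompose the restrictions of representations induced from these and from arbitrary unitary representations of general linear groups.
\end{abstract}

\maketitle
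\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $E/F$ be a quadratic extension of $p$-adic fields. Let $W\subset V$ be hermitian spaces over $E$ of dimensions $n\geq1$ and $n+1$. Put $G=\rU(V)$ and $H=\rU(W)$.

Let $\pi$ be an irreducible unitary representation of $G$. The $L^2$ branching problem asks for the direct integral decomposition
\begin{equation}\label{problem}
\pi|_H\simeq\int^\oplus\sigma\,d\mu_\pi(\sigma).
\end{equation}
For tempered $\pi$ the answer is known. The measure $\mu_\pi$ is the Plancherel measure of $H$, restricted to those $\sigma$ with $\Hom_H(\pi,\sigma)\neq0$ (\cite[\S6]{SV}, \cite{BP20}). These $\sigma$ are described by the local Gan--Gross--Prasad conjecture \cite{GGP12}, a theorem of Beuzart-Plessis \cite{BP15}.

For $\pi$ of Arthur type, Clozel \cite{Clo} predicted that all $\sigma$ in \eqref{problem} have the same Arthur $\SL_2$. Venkatesh \cite{Ven} determined this $\SL_2$ for general linear groups, and Hendrickson's thesis extends his results to classical groups. Gan, Gross and Prasad discuss these works in \cite[\S1]{GGP20}, and point out that they leave open both the spectral decomposition and the question of which representations of the right type occur. The conjectures of \cite{GGP20} concern a different problem, that of smooth quotients. For work on it, see \cite{Chan,Boi} for general linear groups and \cite{Haan,CCW} for classical groups. A smooth quotient need not contribute to \eqref{problem}.

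There are three obstacles to computing \eqref{problem} for non-tempered $\pi$.
\begin{itemize}
\item The integrals of matrix coefficients which solve the tempered case can diverge once a Langlands exponent of $\pi$ reaches $1/2$.
\item Unlike $\GL_n\subset\GL_{n+1}$, the group $H$ lies in no proper parabolic subgroup of $G$.
\item The measure $\mu_\pi$ need not be absolutely continuous with respect to the Plancherel measure, even if $\pi|_H$ is tempered.
\end{itemize}

In this paper we solve the problem when all exponents of $\pi$ are at most $1/2$. If $V$ and $W$ have the same Witt index, these are exactly the $\pi$ with tempered restriction. Thus let $\pi$ be the Langlands quotient of
\begin{equation}\label{standard}
\delta_1|\det|^{s_1}\times\cdots\times\delta_l|\det|^{s_l}\rtimes\pi_0,\qquad \tfrac12\geq s_1\geq\cdots\geq s_l>0,
\end{equation}
where the $\delta_i$ are discrete series of general linear groups and $\pi_0$ is tempered. Let $\varphi_1$ be the sum of the L-parameters of the $\delta_i$ with $s_i=1/2$. Let $\varphi_1^\flat$ be its largest summand which is conjugate self-dual of sign $(-1)^{n-1}$. For tempered $\sigma$, let $m(\pi_0,\sigma)\in\{0,1\}$ be the Bessel multiplicity, which is given by root numbers (cf. \S\ref{subsection parameters}). Our main result (Theorem \ref{main theorem} and Corollary \ref{Arthur}) is the following.

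\begin{theorem*}
Suppose that $\pi$ is unitary. Then \eqref{problem} is multiplicity free, and $\mu_\pi$ is carried by
\[
\Sigma(\pi)=\{\sigma\text{ irreducible tempered}\mid \varphi_1^\flat\subset\varphi_\sigma,\ m(\pi_0,\sigma)=1\}.
\]
More precisely:
\begin{itemize}
\item $\Sigma(\pi)$ is parametrized by countably many compact tori, and $\mu_\pi$ is equivalent to the sum of their Haar measures;
\item the inner product of $\pi$ is the integral of regularized local periods against an explicit residue of the Plancherel measure;
\item if $\pi$ lies in the L-packet of an Arthur parameter $(\varphi_1\boxtimes S_2)\oplus\varphi_0$ with $\varphi_0$ tempered, and we write $\varphi_\sigma=\varphi_1\oplus\varphi'$, then the density of this residue, suitably normalized, is given by the adjoint $\gamma$-factor of $\varphi'$.
\end{itemize}
\end{theorem*}

Here $S_2$ is the two-dimensional representation of the Arthur $\SL_2$. No genericity, cuspidality or multiplicity assumption is made on the data \eqref{standard}. Corollary \ref{Speh} extends the result to induced representations with arbitrarily large exponents. We do not settle \eqref{problem} for all Arthur parameters: general blocks of good parity and size at least three remain open. Orthogonal groups are not treated either.

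We deform the exponents to $s_i-u$, apply the Plancherel formula of $H$, and let $u$ tend to $0$. Continuation of a Plancherel formula in the inducing parameter has been used for real groups in \cite{Wei,DF}. Our orbit analysis follows \cite[\S15]{GGP12} and \cite{MW}. The limit of measures is of the same kind as the one computed by Beuzart-Plessis in \cite{BP21}. Residues of the $\mu$-function were related to formal degrees in \cite{Hei}, and compared with a factorization of the adjoint $\gamma$-factor in \cite{Wang}. The main point here is to find the exact order of the deformed period along $s_i=1/2$. We do so by passing to a larger pair of groups, where it can be read off from a zero of the $\mu$-function.

The paper is organized as follows. In \S\ref{section preliminaries} we fix notation and state the results that we quote. In \S\ref{section functionals} we construct normalized invariant functionals, and in \S\ref{section period} we compute the divisor of the local period. The limit of measures is treated in \S\ref{section measures}. We prove the main theorem in \S\ref{section main} and give the applications in \S\ref{section applications}.

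\section{Preliminaries}\label{section preliminaries}
\subsection{Notation}\label{subsection notation}
We keep the following conventions.
\begin{itemize}
\item $\varpi$ is a uniformizer of $E$, $|\varpi|=q^{-1}$ is its normalized absolute value, and $c$ is the conjugation of $E/F$.
\item For a representation $\tau$ of $\GL_r(E)$, put $\tau_t=\tau|\det|^t$ and $\tau^*=(\tau^c)^\vee$. The symbols $\tau^c_t,\tau^\vee_t,\tau^*_t$ denote the twists of $\tau^c,\tau^\vee,\tau^*$ by $|\det|^t$.
\item Parabolic induction ($\Ind$, $\times$, $\rtimes$) and Jacquet modules are normalized. Discrete series are unitary. The pairings $\langle\cdot,\cdot\rangle$ are bilinear.
\item $V=W\oplus E_+$ for a hermitian line $E_+$. Its opposite is $E_-$, and $\HH=E_+\oplus E_-$ is the hyperbolic plane.
\item $P_j\subset G$ and $Q_j\subset H$ are stabilizers of isotropic $j$-spaces, and $M_j$ is a Levi factor of $Q_j$. If the space lies in $W$, then $Q_j=P_j\cap H$, and the modulus characters satisfy $\Delta_{P_j}=|\det_{\GL_j}|\,\Delta_{Q_j}$ on $Q_j$.
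\item The exponent of a representation of $\GL_j(E)$ with central character $\omega$ is the real number $t$ with $|\omega|=|\det|^t$.
\end{itemize}
We use Casselman's criterion in the following form. The $\GL_j$-parts of the Jacquet module of a tempered representation have exponents $\geq0$ along $Q_j$ and $\leq0$ along $\bar Q_j$, strictly so for a discrete series. A discrete series of $\GL_r(E)$ is attached to a segment. Its proper initial segments have positive exponents, its proper final segments have negative exponents, and its derivatives are its initial segments \cite{Zel}.

\subsection{Families and the Plancherel formula}
\begin{itemize}
\item A \emph{family} is induced from an irreducible representation of a Levi subgroup, twisted by variable powers of $|\det|$. It is realized on a fixed space. Its parameters $\lambda_i$ range over a complex torus with coordinates $q^{\lambda_i}$.
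\item ``General'' means outside a proper Zariski closed subset. The general member of a family is irreducible \cite[VI.8]{Ren}, and the imaginary parameters are Zariski dense.
\item A family of multilinear maps is \emph{rational} if its entries are rational functions with a common denominator. Its order $\ord_D$ along a prime divisor $D$ is the least order of an entry. Standard intertwining operators are rational \cite[IV.1]{Wal}.
\end{itemize}
The tempered representations of $H$ are the constituents, for imaginary $x$, of the families
\begin{equation}\label{sigma}
\sigma_x=\delta'_{1,x_1}\times\cdots\times\delta'_{l',x_{l'}}\rtimes\sigma_0,
\end{equation}
where the $\delta'_j$ and $\sigma_0$ are discrete series. Choose one family in each association class and let $\Lambda$ be its compact torus of imaginary parameters. For $\Psi$ in the Harish-Chandra Schwartz space of $H$, the Plancherel formula \cite{Wal} reads
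\begin{equation}\label{Plancherel}
\Psi(1)=\sum_\Lambda\int_\Lambda\tr\sigma_x^\vee(\Psi)\,\mu(x)\,dx.
\end{equation}
Only finitely many $\Lambda$ contribute for functions of a given level.

\subsection{Parameters and tempered branching}\label{subsection parameters}
We use the local Langlands correspondence of \cite{Mok,KMSW}, and so rely on the same foundations as those works. A discrete series of $\GL_r(E)$ is identified with its parameter. We fix an additive character $\psi$ of $F$, use $\psi\circ\tr_{E/F}$ on $E$, and omit both from $\gamma$-factors.

Put $\epsilon=(-1)^{n-1}$. Let $\Phi_N$ be the set of tempered $N$-dimensional representations of the Weil--Deligne group of $E$ which are conjugate self-dual of sign $\epsilon$. The tempered parameters of $H$ form $\Phi_n$. For $\varphi\in\Phi_N$ put $\Ad\varphi=\As^{-\epsilon}\varphi$, where $\As^\pm$ are the Asai representations. We call $\delta\simeq\delta^*$ \emph{good} if its sign is $\epsilon$, and \emph{bad} otherwise. The parameter of \eqref{sigma} is
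\[
\varphi_x=\varphi_{\sigma_0}\oplus\bigoplus_j\big(\delta'_{j,x_j}\oplus\delta'^{\,*}_{j,-x_j}\big),
\]
and $\varphi_{\sigma_0}$ is a sum of distinct good representations.

Let $V=V_0\oplus\HH^k$ and let $\pi_0$ be a representation of $\rU(V_0)$. If $k\geq1$, then $W=V_0\oplus\HH^{k-1}\oplus E_-$. Let $B\subset H$ be the corresponding Bessel subgroup, with its character $\xi$ \cite[\S12]{GGP12}, and put
\[
\cS(\pi_0)=\ind_B^H(\pi_0\otimes\xi),\qquad m(\pi_0,\sigma)=\dim\Hom_H(\cS(\pi_0),\sigma).
\]
Here $\ind$ is compact induction, and replacing $\xi$ by $\xi^{-1}$ gives an isomorphic representation. For $k=0$ put $\cS(\pi_0)=\pi_0|_H$.

\begin{fact}[\cite{AGRS,GGP12,BP15,BP20}]\label{GGP}
Let $\pi_0$ and $\sigma$ be irreducible.
\begin{enumerate}
\item We have $m(\pi_0,\sigma)\leq1$.
\item Given two tempered parameters, exactly one pair in their packets, over all relevant pure inner forms, has $m=1$. It is given by the root number recipe of \cite[\S17]{GGP12}, applied to $(\pi_0,\sigma^\vee)$.
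\item For tempered representations, $m$ is invariant under unitary parabolic induction. Thus $m(\pi_0,\sigma_x)$ is constant on $\Lambda$, and for a discrete series $\delta$ both $m(\delta\rtimes\pi_0,\sigma)$ and $m(\pi_0,\delta\rtimes\sigma)$ equal $m(\pi_0,\sigma)$ whenever they are defined.
\item For tempered representations and $k=0$, the integral over $H$ of products of coefficients of $\pi_0$ and $\sigma^\vee$ converges. It is not identically zero if and only if $m(\pi_0,\sigma)=1$.
\end{enumerate}
\end{fact}

We call the family $\sigma_x$ \emph{distinguished} (for $\pi_0$) if $m(\pi_0,\sigma_x)=1$ on $\Lambda$.

Define a measure $\mu_N$ on $\Phi_N$ as follows. Consider a family $\varphi_{iy}$, $y\in\RR^{l'}$, of the above shape, whose discrete part has $b$ summands. Near a general point $y$ is a local coordinate on $\Phi_N$, and we put
\begin{equation}\label{HII}
d\mu_N=2^{-b}\lim_{s\to0}\big|s^{-l'}\gamma(s,\Ad\varphi_{iy})\big|\,\frac{dy}{(2\pi)^{l'}}.
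\end{equation}
The following was conjectured in \cite{HII}.

\begin{fact}[{\cite[Theorem 3]{BP21}}]\label{density}
For a suitable Haar measure on $H$, the Plancherel measure on each family \eqref{sigma} is given by \eqref{HII}.
\end{fact}

For a discrete series $\delta$, put
\begin{equation}\label{e}
e(\delta,\sigma_0)=\begin{cases}1&\text{if $\delta$ is bad or $\delta\subset\varphi_{\sigma_0}$},\\0&\text{otherwise}.\end{cases}
\end{equation}
For general $x\in\Lambda$, the $\mu$-function of $\delta_y\otimes\sigma_x$ is a constant multiple of $|\gamma(y,\delta\otimes\varphi_x^\vee)\gamma(2y,\As^{-\epsilon}\delta)|^2$ on the imaginary axis. It vanishes to order $2e(\delta,\sigma_0)$ at $y=0$.

\begin{fact}[{\cite[\S9]{GI}}]\label{irreducible}
If the adjoint L-function of a parameter is regular at $1$, then its standard modules are irreducible. In particular $\delta_s\rtimes\pi_0$ is irreducible for irreducible tempered $\pi_0$ and $0<s<1/2$.
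\end{fact}

\section{Invariant Functionals}\label{section functionals}
Throughout \S\S\ref{section functionals}--\ref{section period} we fix
\begin{itemize}
\item discrete series $\delta_1,\dots,\delta_l$ of total size $k\geq1$, an irreducible tempered $\pi_0$, and $s\in(0,\frac12]^l$;
\item a distinguished family $\sigma_x$ and a point $x_0\in\Lambda$.
\end{itemize}
Let $T$ be the torus of parameters $(\lambda,x)$ and let $\mathbf p=(s,x_0)\in T$. Put
\begin{align*}
I_\lambda&=\tau(\lambda)\rtimes\pi_0,\qquad \tau(\lambda)=\delta_{1,\lambda_1}\times\cdots\times\delta_{l,\lambda_l},\\
I'_\lambda&=\Ind_{\bar P_k}^G(\tau(\lambda)^\vee\otimes\pi_0^\vee)\simeq\delta^c_{l,\lambda_l}\times\cdots\times\delta^c_{1,\lambda_1}\rtimes\pi_0^\vee.
\end{align*}
A \emph{companion} is a family $\theta_1\times\cdots\times\theta_l\rtimes\pi_0^\vee$ which has, for each $i$, one factor $\delta^c_{i,\lambda_i}$ or $\delta^\vee_{i,-\lambda_i}$, in any order. Both $I'_\lambda$ and $I_\lambda^\vee$ are companions.

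\subsection{Integrals of coefficients}
For $f\in I_\lambda$, $f^\vee\in I^\vee_\lambda$, $v\in\sigma_x$ and $v'\in\sigma_x^\vee$, put
\[
\alpha(f,f^\vee,v,v')=\int_H\langle I_\lambda(h)f,f^\vee\rangle\langle v,\sigma_x^\vee(h)v'\rangle\,dh.
\]
Let $w$ be the Witt index of $W$, and let $z_j=\varpi\in\GL_j(E)\subset M_j$ for $1\leq j\leq w$. Write $z^a=\prod z_j^{a_j}$ for $a\in\ZZ_{\geq0}^w$. For a special maximal compact subgroup $K$ in good position, $H$ is the disjoint union of the cosets $Kz^aK=Kz^{-a}K$. Put $K_j=K\cap M_j$. By the volume formula of \cite[\S3.2]{Mac}, there are constants $C_j$ with
\begin{equation}\label{volume}
\vol(Kz^aK)=C_j\,\Delta_{Q_j}(z^a)^{-1}\vol(K_jz^aK_j)\qquad(a_j\geq1).
\end{equation}
Let $\alpha[a]$ be the contribution of $Kz^aK$ to $\alpha$.

\begin{lemma}\label{rational}
If $|\Re\lambda_i|<1/2$ for all $i$, the coefficients of $I_\lambda$ restrict to Schwartz functions on $H$, and $\alpha$ converges and is regular for $x$ near $\Lambda$. It extends to a rational family on $T$.
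\end{lemma}
\begin{proof}
For large $a_j$, both coefficients on $Kz^aK$ are given by Casselman's pairing on the Jacquet modules along $P_j$ and $Q_j$. The bound on $a_j$ depends only on the levels of the vectors (\cite[I.4]{Wal}, \cite[VI.9]{Ren}). By \eqref{volume}, $\alpha[a]$ then satisfies a linear recurrence in $a_j$. Its characteristic roots, with multiplicity, are
\begin{equation}\label{roots}
\zeta=q^{-j/2}\chi(z_j)\chi'(z_j),
\end{equation}
where $\chi$ and $\chi'$ are the central characters of the pieces given by the geometric lemma for $I_\lambda$ and $\sigma_x^\vee$. These are monomials on $T$, so $\alpha$ is rational with denominator $\prod(1-\zeta)$.

Casselman's criterion gives $|\chi(z_j)|\leq q^{j\max|\Re\lambda_i|}$, and $|\chi'(z_j)|\leq1$ on $\Lambda$. This proves convergence. It also shows that a coefficient of $I_\lambda$ is bounded on $Kz^aK$ by Harish-Chandra's function $\Xi^H$ times an exponentially decreasing function of $a$.
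\end{proof}

\subsection{The orbit filtration}
The next lemma is the standard orbit computation, cf. \cite[\S15]{GGP12} and \cite{MW}.

\begin{lemma}\label{Mackey}
Let $\theta$ be a smooth representation of $\GL_k(E)$. Then $(\theta\rtimes\pi_0)|_H$ has a filtration, functorial in $\theta$, whose bottom piece is $\theta^{(k)}\otimes\cS(\pi_0)$. The other pieces have the form
\[
\Ind_{Q_j}^H\big((\theta^{(k-j)})_{1/2}\otimes Y_j\big),\qquad 1\leq j\leq\min(k,w),
\]
where $\theta^{(i)}$ is the $i$-th derivative and the $Y_j$ are smooth.
\end{lemma}
\begin{proof}
By Witt's theorem, $H$ has at most two orbits on the isotropic $k$-spaces of $V$. Those inside $W$ form a closed orbit, if they exist, and it gives the piece $j=k$.

The other orbit is open. It contains the sum of an isotropic $(k-1)$-space of $\HH^{k-1}$ and an isotropic line of $E_+\oplus E_-$. The stabilizer $R$ of this space is the inverse image in $Q_{k-1}$ of $\GL_{k-1}(E)\times\rU(V_0)$. It maps onto $\mathrm{Mir}\times\rU(V_0)$ in the Levi quotient of $P_k$, where $\mathrm{Mir}\subset\GL_k(E)$ is the mirabolic subgroup, and $\Delta_{P_k}|_R=\Delta_R$. So the open orbit contributes the normalized compact induction of $\theta|_{\mathrm{Mir}}\otimes\pi_0$ from $R$.

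By \cite[\S3]{BZ}, $\theta|_{\mathrm{Mir}}$ has a filtration with pieces $(\Phi^+)^{i-1}\Psi^+(\theta^{(i)})$. Induction in stages gives the lemma, with $j=k-i$.
\end{proof}

For our families, the Jacquet integral identifies the top derivative with $\CC$ for every $\lambda$. Thus $\cS=\cS(\pi_0)$ embeds in $I_\lambda$, and $\cS'=\cS(\pi_0^\vee)$ embeds in each companion, regularly in $\lambda$. By second adjointness and a comparison of exponents,
\begin{equation}\label{no boundary}
\Hom_H(I_\lambda/\cS,\sigma)=0\qquad(\sigma\text{ tempered},\ \Re\lambda_i>-\tfrac12).
\end{equation}
The same holds for a companion whose factors have exponents $>-\frac12$.

\begin{lemma}\label{pairing}
The pairing of $I_\lambda$ with $I_\lambda^\vee$ restricts on $\cS\times\cS'$ to $C(\lambda)$ times a fixed pairing, where $C$ is regular and nowhere zero.
\end{lemma}
\begin{proof}
The pairing is an integral over $R\backslash H$ of the pairing of $\tau(\lambda)$ with $\tau(\lambda)^\vee$. The bottom pieces of these two representations of $\mathrm{Mir}$ are Gelfand--Graev representations. They have a unique invariant pairing up to a scalar \cite[\S3]{BZ}, and this defines $C(\lambda)$.

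If $C(\lambda)=0$, the bottom piece of $\tau(\lambda)^\vee$ embeds in the smooth dual of the quotient of $\tau(\lambda)$ by its bottom piece. This dual is filtered by representations $(\widehat\Phi^+)^{i-1}\Psi^+(\cdot)$ with $i<k$, whose $k$-th derivatives vanish. This is impossible, since derivatives are exact.
\end{proof}

We say that a prime divisor of $T$ is \emph{moving of index $i$} if it is a component of one of the loci
\[
\delta_{i,\lambda_i-1/2}\simeq\delta'_{j,x_j},\qquad \delta_{i,\lambda_i-1/2}\simeq\delta'^{\,*}_{j,-x_j}.
\]
It is \emph{exceptional} for a companion $X_\lambda$ if, in addition, $\delta^\vee_{i,-\lambda_i}$ is a factor of $X_\lambda$.

\begin{lemma}\label{exceptional}
Let $D$ be either $T$ or a prime divisor through $\mathbf p$. At a general point of $D$ we have $\Hom_H(I_\lambda/\cS,\sigma_x)=0$. If $D$ is not exceptional for the companion $X_\lambda$, we also have $\Hom_H(X_\lambda/\cS',\sigma_x^\vee)=0$ there.
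\end{lemma}
\begin{proof}
Suppose that the second space is nonzero on a dense subset of $D$. Write $X_\lambda=\theta\rtimes\pi_0^\vee$. By Lemma \ref{Mackey} and second adjointness, for some $j\geq1$ a constituent $\omega$ of $(\theta^{(k-j)})_{1/2}$ agrees with a $\GL_j$-part $\omega'$ of the Jacquet module of $\sigma_x^\vee$ along $\bar Q_j$.

The cuspidal support of $\omega$ is a union of initial segments of the factors of $\theta_{1/2}$. That of $\omega'$ is a union of final segments of the $\delta'^{\,\vee}_{a,-x_a}$ and $\delta'^{\,c}_{a,x_a}$, together with a part coming from $\sigma_0^\vee$. There are finitely many ways to match such supports, and each is a closed condition. So one matching holds on all of $D$, and in particular at $\mathbf p$.

If the $i$-th factor contributes to $\omega$, then $\lambda_i$, or some $\lambda_i\pm x_a$, is locally constant on $D$. Hence $D\neq T$. As $D$ has codimension one, only one index $i$ contributes, and all members of the support of $\omega'$ depend on $x$ in the same way.

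At $\mathbf p$ the exponent of $\omega$ is $\geq0$, with equality only if $s_i=1/2$ and $\omega=\delta^\vee_{i,1/2-\lambda_i}$. If $\omega'$ comes from $\sigma_0^\vee$, its exponent is negative. Otherwise $\omega'$ is a final segment of one block, and its exponent is $\leq0$, with equality only for the whole block. Therefore $D$ is exceptional. For $I_\lambda$ the exponent of $\omega$ at $\mathbf p$ is positive, so no matching exists.
\end{proof}

\begin{proposition}\label{functionals}
There are rational families of $H$-maps $Z:I_\lambda\to\sigma_x$ and, for each companion, $Z^X:X_\lambda\to\sigma_x^\vee$, with the following properties.
\begin{enumerate}
\item $Z|_\cS$ is independent of $\lambda$, and $Z^X|_{\cS'}$ is independent of $\lambda$ and $X$.
\item $Z$ is regular and nonzero at $\mathbf p$. We have $\ord_DZ^X=0$ for each prime divisor $D\ni\mathbf p$ which is not exceptional for $X$. If no exceptional divisor passes through $\mathbf p$, then $Z^X$ is regular and nonzero at $\mathbf p$.
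\item With $Z^\vee=Z^{I^\vee}$, we have $\alpha(f,f^\vee,v,v')=C(\lambda)\langle Zf,v'\rangle\langle v,Z^\vee f^\vee\rangle$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{pairing}, $\alpha$ restricts on $\cS\times\cS'$ to $C(\lambda)A_x$, where $A_x$ is independent of $\lambda$. Take $\lambda$ general and imaginary. Lemma \ref{rational} shows that $A_x$ is regular at $x_0$. Fact \ref{GGP} and \eqref{no boundary} show that $A_{x_0}\neq0$.

Choose $f_0,f_0^\vee,v_0,v'_0$ with $A_{x_0}(f_0,f_0^\vee,v_0,v'_0)\neq0$, and put
\[
\langle Zf,v'\rangle=\frac{\alpha(f,f_0^\vee,v_0,v')}{C(\lambda)},\qquad
\langle v,Z^\vee f^\vee\rangle=\frac{\alpha(f_0,f^\vee,v,v'_0)}{C(\lambda)A_x(f_0,f_0^\vee,v_0,v'_0)}.
\]
Multiplicity one at general points gives (3). The restrictions of $Z$ and $Z^\vee$ to $\cS$ and $\cS'$ are independent of $\lambda$, and they are regular and nonzero at $x_0$.

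For another companion $X$, compose $Z^\vee$ with the intertwining operator $X_\lambda\to I_\lambda^\vee$. The restriction of the result to $\cS'$ is nonzero by Lemma \ref{exceptional}, and proportional to $Z^\vee|_{\cS'}$ by Fact \ref{GGP}(1). We rescale it to obtain (1).

By (1), none of these maps vanishes along a divisor $D\ni\mathbf p$. If one had a pole along $D$, its leading term would be a nonzero map killing $\cS$ or $\cS'$ at a general point of $D$. Lemma \ref{exceptional} excludes this unless $D$ is exceptional. Since $T$ is smooth, (2) follows.
\end{proof}

In particular $Z':=Z^{I'}$ is regular and nonzero at $\mathbf p$.

\section{The Local Period}\label{section period}
Let $\cM(\lambda):I'_\lambda\to I_\lambda^\vee$ be the standard intertwining operator. It is regular and nonzero when all $\Re\lambda_i>0$. The period that we need is
\[
\beta(f,f',v,v')=\alpha(f,\cM(\lambda)f',v,v').
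\]
In this section we compute its divisor at $\mathbf p$.

\subsection{A residue}
Write $V=V'\oplus\HH^r$ and $W=W'\oplus\HH^r$. Let $\delta$ be a discrete series of $\GL_r(E)$. Let $\pi'$ and $\sigma'$ be irreducible tempered representations of $\rU(V')$ and $\rU(W')$ with $m(\pi',\sigma')=1$. In this subsection we take
\[
I_t=\delta_t\rtimes\pi',\qquad\sigma_y=\delta_y\rtimes\sigma'.
\]
Let $J_G(t)$ and $J_H(y)$ be the standard intertwining operators from $I_t$ and $\sigma_y^\vee$ to the representations induced from $\bar P_r$ and $\bar Q_r$.

By Fact \ref{GGP}, the integral of coefficients of $\pi'$ and $\sigma'^\vee$ factors as $\ell\otimes\ell'$, with nonzero maps $\ell:\pi'\to\sigma'$ and $\ell':\pi'^\vee\to\sigma'^\vee$. When $t=\frac12+y$, restriction of functions to $H$, followed by $\ell$ or $\ell'$, defines $H$-maps
\[
\mathcal R:\Ind_{\bar P_r}^G(\delta_t\otimes\pi')\to\Ind_{\bar Q_r}^H(\delta_y\otimes\sigma'),\qquad \mathcal R':I_t^\vee\to\sigma_y^\vee.
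\]
Neither map kills a nonzero $G$-subrepresentation, because the values at $1$ of its functions fill the inducing representation.

\begin{proposition}\label{residue}
The family $\alpha$ has a simple pole along $t=\frac12+y$. Up to a nonzero constant, its residue is
\[
\langle\mathcal RJ_G(t)f,J_H(y)v'\rangle\,\langle v,\mathcal R'f^\vee\rangle.
\]
\end{proposition}
\begin{proof}
Take $y$ general and imaginary, put $t=\frac12+y$, and consider the roots \eqref{roots}. The $\GL_j$-part of a piece of the Jacquet module of $I_t$ consists of an initial segment of $\delta_t$, an initial segment of $\delta^*_{-t}$, and a part from $\pi'$. Hence $|\zeta|<1$ unless $j=r$ and this part is $\delta^*_{-t}$.

In that case $q^{-r/2}\chi(z_r)$ is a constant times $q^{ry}$. So $\zeta=1$ requires $\chi'(z_r)$ to be a constant times $q^{-ry}$, which happens only for the piece $\delta^c_y\otimes\sigma'^\vee$. Each of these two pieces occurs once. Thus exactly one root equals $1$, namely $q^{r(t-1/2-y)}$.

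It follows that the pole is at most simple. Up to a constant, the residue is obtained by taking the part of $\alpha[a]$ which belongs to this root and summing over the $a_j$ with $j\neq r$. The sum converges absolutely.

Both pieces come from open Bruhat cells. For $k_1,k_2\in K$ and $g=z^{-a}$, their contributions to the two coefficients at $k_2^{-1}gk_1$ are constant multiples of
\begin{gather*}
\Delta_{\bar P_r}(g)^{1/2}\big\langle(\delta_t\otimes\pi')(g)\,(J_Gf)(k_1),\,f^\vee(k_2)\big\rangle,\\
\Delta_{\bar Q_r}(g)^{1/2}\big\langle v(k_2),\,(\delta_y\otimes\sigma')^\vee(g)\,(J_Hv')(k_1)\big\rangle.
\end{gather*}
Indeed, this is Langlands' limit formula where the intertwining integrals converge, and it extends to general parameters by rationality; cf. \cite[V.1]{Wal}.

By \eqref{volume} and the Cartan decomposition of $M_r$, the residue is therefore a constant times
\[
\int_{K\times K}\int_{M_r/z_r^\ZZ}\big\langle(\delta_y\otimes\pi')(g)J_Gf(k_1),f^\vee(k_2)\big\rangle\big\langle v(k_2),(\delta_y\otimes\sigma')^\vee(g)J_Hv'(k_1)\big\rangle\,dg\,dk_1dk_2.
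\]
We evaluate the inner integral by Schur orthogonality for $\delta$ and by the factorization $\ell\otimes\ell'$. This gives the stated formula, which is not identically zero.
\end{proof}

\subsection{The divisor}
Put
\begin{equation}\label{P}
\cP(\lambda)=\prod_{\substack{s_i=1/2\\ \delta_i\text{ good}}}(1-2\lambda_i)\prod_{\substack{i<j,\ s_i=s_j=1/2\\ \delta_j\simeq\delta_i^*}}(1-\lambda_i-\lambda_j).
\end{equation}

\begin{theorem}\label{divisor}
Up to a rational function which is regular and nonzero at $\mathbf p$, we have
\[
\beta(f,f',v,v')=\cP(\lambda)\prod_{i=1}^lL(\tfrac12-\lambda_i,\delta_i^\vee\otimes\varphi_x)\cdot\langle Zf,v'\rangle\langle v,Z'f'\rangle.
\]
\end{theorem}
\begin{proof}
By multiplicity one, $\beta=\Gamma\cdot Z\otimes Z'$ for a rational function $\Gamma$. By Proposition \ref{functionals}, $\ord_D\Gamma=\ord_D\beta$ for every prime divisor $D\ni\mathbf p$. It suffices to compute these orders.

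Near $\mathbf p$, the $i$-th L-factor has a simple pole along each moving divisor of index $i$. It has a simple pole along $\lambda_i=1/2$ if $s_i=1/2$ and $\delta_i\subset\varphi_{\sigma_0}$, and it has no other poles. We distinguish three cases.

\smallskip
\emph{Case 1: $D$ is neither moving nor of the form $\lambda_i=1/2$.} Here $Z$ and all $Z^X$ have order $0$. The operator $\cM$ is a composite of rank one operators between companions. There is one for each $i$ and one for each pair $\{i,j\}$.

The first kind is induced from $\delta^c_{i,\lambda_i}\rtimes\pi_0^\vee\to\delta^\vee_{i,-\lambda_i}\rtimes\pi_0^\vee$. It is an isomorphism at a general point of $D$. This follows from generic irreducibility if $\lambda_i$ varies on $D$, and from Fact \ref{irreducible} if $\lambda_i=s_i<1/2$ on $D$. So it does not change the order.

The second kind exchanges adjacent factors $\delta^c_{i,\lambda_i}$ and $\delta^\vee_{j,-\lambda_j}$. By Lemma \ref{Mackey}, it acts on $\cS'$ as it does on the top derivative, that is, by the inverse of Shahidi's local coefficient. By \cite{Sha}, this scalar is $\gamma(\lambda_i+\lambda_j,\delta_i^c\otimes\delta_j)^{-1}$ up to a monomial. By Proposition \ref{functionals}(1), the two functionals $Z^X$ are related by the same scalar. It is a unit at $\mathbf p$ unless $s_i=s_j=1/2$ and $\delta_j\simeq\delta_i^*$, in which case it is a unit times $1-\lambda_i-\lambda_j$. Thus $\ord_D\beta=\ord_D\cP$.

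\smallskip
\emph{Case 2: $D$ is moving of index $i$.} Then $D$ projects onto the torus of the $\lambda$ and onto that of the $x$. So all intertwining operators of $G$ and of $H$ are isomorphisms at its general point, and $\ord_D\beta=\ord_D\alpha$.

We may therefore rewrite the families as $\delta_{i,t}\rtimes\pi'$ and $\delta_{i,y}\rtimes\sigma'$, with $D$ given by $t=\frac12+y$. Take the remaining parameters general and imaginary. Then $\pi'$ and $\sigma'$ are irreducible tempered, and $m(\pi',\sigma')=1$ by Fact \ref{GGP}(3). Proposition \ref{residue} gives $\ord_D\beta=-1$.

\smallskip
\emph{Case 3: $D$ is $\lambda_i=1/2$.} Write $\delta=\delta_i$, $t=\lambda_i$, $e=e(\delta,\sigma_0)$ and $\kappa=\ord_D\beta$. Let $\eta=1$ if $\delta\simeq\delta^*$, and $\eta=0$ otherwise. We must show that $\kappa=1$ if $\delta$ is good and not contained in $\varphi_{\sigma_0}$, and that $\kappa=0$ otherwise. By \eqref{e}, this says that
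\[
\kappa=\eta-e.
\]

Take $x$ and the $\lambda_j$, $j\neq i$, general and imaginary. Put $\sigma=\sigma_x$, and let $\pi'$ be induced from $\pi_0$ and the $\delta_{j,\lambda_j}$, $j\neq i$. Intertwining operators which are invertible at $t=1/2$ identify $I'_\lambda$ and $I_\lambda^\vee$ with
\[
X_t=\delta^c_t\rtimes\pi'^\vee,\qquad Y_t=\delta^\vee_{-t}\rtimes\pi'^\vee.
\]
They carry $\cM$ to a multiple of the standard operator $\cM_t:X_t\to Y_t$. The factor is a unit at $t=1/2$, since both operators are regular and nonzero there. By Proposition \ref{functionals},
\begin{equation}\label{kappa}
\kappa=\ord_{t=1/2}(Z^Y\circ\cM_t),
\end{equation}
where $Z^Y:Y_t\to\sigma^\vee$ is a rational family of order $0$ at $t=1/2$. By multiplicity one, any such family can be used.

Let $r$ be the size of $\delta$. Add $\HH^r$ to both $V$ and $W$, and call the resulting groups $G^+\supset H^+$. The sign $\epsilon$ is unchanged. With two new variables $t'$ and $y$, put
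\[
X^+=\delta^\vee_{-t'}\rtimes X_t,\qquad Y^+=\delta^\vee_{-t'}\rtimes Y_t,\qquad\sigma^+_y=\delta_y\rtimes\sigma.
\]
Let $\cM^+:X^+\to Y^+$ be induced by $\cM_t$. Define $\kappa^+$ by \eqref{kappa} for these data and general $(t',y)$. We show that $\kappa^+=\eta-e$ and that $\kappa^+=\kappa$.

\smallskip
\emph{Proof that $\kappa^+=\eta-e$.} Take $t'$ general and imaginary, and put $\pi^+=\delta_{t'}\rtimes\pi'$. This is an irreducible tempered representation of $G$ with $m(\pi^+,\sigma)=1$. The integer $\kappa^+$ is the order along $t=1/2$ of the period $\beta^+$ of $\delta_t\rtimes\pi^+$ and $\sigma^+_y$.

Apply Proposition \ref{functionals} and Cases 1 and 2 to $\beta^+$ at $(t,y)=(\frac12,0)$. Since $x$ is general, we get
\[
\beta^+=\frac{(t-\frac12)^{\kappa^+}}{(t-\frac12-y)(t-\frac12+y)^\eta}\cdot\beta_0,
\]
with $\beta_0$ regular and nonzero at that point. So the residue of $\beta^+$ along $t=\frac12+y$ has order $\kappa^+-\eta$ at $y=0$.

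On the other hand, this residue is given by Proposition \ref{residue}, with $f^\vee=\cM f'$. The maps $\mathcal RJ_G$ and $\mathcal R'\cM$ are regular and nonzero at $t=1/2$. On the imaginary axis, $J_H(y)^*J_H(y)$ is a constant divided by the $\mu$-function, which vanishes to order $2e$ at $0$. Hence $y^eJ_H(y)$ is regular and invertible at $0$, and the residue has order $-e$. Thus $\kappa^+=\eta-e$.

\smallskip
\emph{Proof that $\kappa^+=\kappa$.} Choose $y_0$ general and imaginary, and consider the point
\[
\mathbf p^+:\quad(t',t,y)=(\tfrac12+y_0,\tfrac12,y_0).
\]
The intertwining operators $X^+\to\delta^c_{t'}\rtimes X_t$ and $Y^+\to\delta^c_{t'}\rtimes Y_t$ are regular and invertible at $\mathbf p^+$, because each of their rank one factors has a general argument. Their targets are companions for the data $(\delta_{y_0},\delta;\pi')$. No divisor through $\mathbf p^+$ is exceptional for them, since such a divisor would have the index of $t$, and $y_0,x$ are general.

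Proposition \ref{functionals} thus gives families $Z^{X^+}$ and $Z^{Y^+}$ of maps to $(\sigma^+_y)^\vee$ which are regular and nonzero at $\mathbf p^+$. Near $\mathbf p^+$ the operator $\cM^+$ is invertible off $t=1/2$. Consequently
\begin{equation}\label{local form}
Z^{Y^+}\circ\cM^+=(\text{a unit at }\mathbf p^+)\cdot(t-\tfrac12)^{\kappa^+}Z^{X^+}.
\end{equation}

Now fix $(t',y)=(\frac12+y_0,y_0)$. Restriction of functions to $H^+$ is a surjection $Y^+\to\delta^\vee_{-y_0}\rtimes(Y_t|_H)$, and similarly for $X^+$. Composing with $Z^Y$ gives a family $Y^+\to(\sigma_{y_0}^+)^\vee$ of order $0$ at $t=1/2$. By multiplicity one it equals $Z^{Y^+}$ up to a unit. Its composite with $\cM^+$ has order $\kappa$ by \eqref{kappa}, and order $\kappa^+$ by \eqref{local form}. This completes the proof.
\end{proof}

\section{Spectral Measures}\label{section measures}
In this section $\varphi_1=\bigoplus m_\delta\,\delta$ is a tempered parameter with $\varphi_1\simeq\varphi_1^*$. The parameter $\varphi_1^\flat$ is obtained by removing one copy of each bad $\delta$ with $m_\delta$ odd. For each class $\{\delta,\delta^*\}$ put
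\[
d_\delta=\begin{cases}m_\delta(m_\delta+1)/2&\text{if $\delta$ is good},\\ m_\delta(m_\delta-1)/2&\text{if $\delta$ is bad},\\ m_\delta^2&\text{if }\delta\not\simeq\delta^*,\end{cases}
\]
and let $d$ be the sum of the $d_\delta$ over these classes. This is the order of the zero of $\gamma(s,\As^\epsilon\varphi_1)$ at $s=0$.

\begin{proposition}\label{limit}
On each torus $\Lambda$, the measures
\[
u^dL(u,\varphi_1^\vee\otimes\varphi_x)\,\mu(x)\,dx
\]
converge weakly as $u\to0^+$. The set $\{x\in\Lambda\mid\varphi_1^\flat\subset\varphi_x\}$ is a finite union of translates of subtori, and the limit is equivalent to the sum of the Haar measures on its irreducible components.
\end{proposition}
\begin{proof}
The L-factor is positive for $u>0$, as both parameters are tempered and conjugate self-dual. The assertion is local. After twisting the $\delta'_j$ we may work near $x=0$, and we write $x=iy$.

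Fix a class $\{\delta,\delta^*\}$ in $\varphi_1$ and put $m=m_\delta$. Let $y_1,\dots,y_R$ be the coordinates of the blocks $\delta'_j$ in this class. After changes of sign we may suppose that all these blocks equal $\delta$. With $e=e(\delta,\sigma_0)$, put
\[
w_\delta=\begin{cases}
\displaystyle u^{m(m+1)/2-me}\prod_{a<b}(y_a^2-y_b^2)^2\prod_a\frac{y_a^{2e}}{(u^2+y_a^2)^m}&\text{if }\delta\simeq\delta^*,\\[2ex]
\displaystyle u^{m^2}\prod_{a<b}(y_a-y_b)^2\prod_a\frac1{(u^2+y_a^2)^m}&\text{if }\delta\not\simeq\delta^*.
\end{cases}
\]
By Fact \ref{density}, our density is the product of the $w_\delta$, a positive continuous function of $(u,y)$, and a nonzero polynomial in the remaining coordinates. So we can treat each $w_\delta$ separately.

Suppose that $\delta\simeq\delta^*$. Define $j\geq0$ by the condition $N:=2j+e\in\{m,m+1\}$. Then $\varphi_x$ contains the $\delta$-part of $\varphi_1^\flat$ if and only if at least $j$ of the $y_a$ vanish.

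First let $R\leq j$ and put $N'=2R+e$. The substitution $y=ut$ turns $w_\delta(u,y)\,dy$ into
\[
u^{(N'-m)(N'-m-1)/2}\,w_\delta(1,t)\,dt.
\]
We have $w_\delta(1,t)\leq\prod(1+t_a^2)^{N'-2-m}$, which is integrable. If $R<j$, then $N'<m$ and the limit is zero. If $R=j$, the power of $u$ is trivial and the limit is a positive multiple of the Dirac measure at $0$.

Now let $R>j$. By symmetry it suffices to treat the region where $|y_a|\leq|y_b|$ for all $a\leq j<b$. There, for $b>j$,
\[
\prod_{a\leq j}(y_a^2-y_b^2)^2\cdot\frac{y_b^{2e}}{(u^2+y_b^2)^m}\leq y_b^{2(N-m)}.
\]
Substitute $y_a=ut_a$ for $a\leq j$ only. By dominated convergence, the limit on this region is a positive multiple of the measure
\[
\prod_{j<a<b}(y_a^2-y_b^2)^2\prod_{b>j}y_b^{2(N-m)}\,dy_{j+1}\cdots dy_R
\]
on the subspace $y_1=\cdots=y_j=0$.

If $\delta\not\simeq\delta^*$, we argue in the same way with $j=m$. For $R\leq m$ the power of $u$ is $(R-m)^2$, and the majorant is $\prod(1+t_a^2)^{R-1-m}$. For $R>m$ we use $\prod_{a\leq m}(y_a-y_b)^2(u^2+y_b^2)^{-m}\leq4^m$.
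\end{proof}

When $\varphi_1$ has sign $\epsilon$, the limit has a closed form.

\begin{proposition}\label{gamma limit}
Let $\varphi_1\in\Phi_k$ with $k\leq n$. As $u\to0^+$, the measures
\[
\left|\frac{\gamma(2u,\As^\epsilon\varphi_1)}{\gamma(u,\varphi_1^\vee\otimes\varphi)}\right|d\mu_n(\varphi)
\]
converge, on each component of $\Phi_n$, to the image of $\mu_{n-k}$ under $\varphi'\mapsto\varphi_1\oplus\varphi'$.
\end{proposition}
\begin{proof}
The quotient is $u^dL(u,\varphi_1^\vee\otimes\varphi)$ times a positive continuous function. By Proposition \ref{limit}, whose proof involves only parameters, it suffices to compare densities at $\varphi=\varphi_1\oplus\varphi'$ for general $\varphi'$. There $R=j$ for every $\delta\subset\varphi_1$.

Write $\gamma^*$ for the absolute value of the leading Taylor coefficient of a $\gamma$-factor at $0$. We have
\[
\Ad\varphi=\Ad\varphi_1\oplus\Ad\varphi'\oplus\Ind_E^F(\varphi_1^\vee\otimes\varphi'),\qquad
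\Ind_E^F(\varphi_1^\vee\otimes\varphi_1)=\Ad\varphi_1\oplus\As^\epsilon\varphi_1,
\]
and hence
\begin{equation}\label{cancel}
\frac{\gamma^*(\As^\epsilon\varphi_1)\,\gamma^*(\Ad\varphi)}{\gamma^*(\varphi_1^\vee\otimes\varphi)}=\gamma^*(\Ad\varphi').
\end{equation}

Let $S_\delta$ be the compact group $\SO(N)$, $\Sp(m)$ or $\rU(m)$, according as $\delta$ is good, bad or not conjugate self-dual. Its rank is $j$. The map $(y_1,\dots,y_j)\mapsto\varphi_{iy}$ has local degree $n_\delta=2^jj!$ in the first two cases and $n_\delta=j!$ in the third. After the substitution $y=ut$, the limit density is \eqref{cancel} times $2^{-b}\prod_\delta I_\delta$, where $b$ is as in \eqref{HII} and
\[
I_\delta=\frac{2^{d_\delta}}{n_\delta}\int_{\RR^j}\ \prod_{\text{roots }\rho\text{ of }S_\delta}|\rho(t)|\ \prod_a(1+t_a^2)^{-m}\,\frac{dt}{(2\pi)^j}.
\]

Put $t_a=\tan(\theta_a/2)$. For $S_\delta=\SO(m+1)$ or $\rU(m)$, the integrand becomes $2^{-\dim S_\delta}=2^{-d_\delta}$ times the density in Weyl's integration formula. For $S_\delta=\SO(m)$ it becomes $2^{-d_\delta}\det(1+g)$ times that density, and the mean of $\det(1+g)$ over $\SO(m)$ is $2$. The Weyl group of $\SO(N)$ has order $n_\delta$ for $N$ odd and $n_\delta/2$ for $N$ even. For $\Sp(m)$ the integrand is $2^m$ times that for $\SO(m+1)$, while $d_\delta$ is smaller by $m$.

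Thus $I_\delta=1$ unless $\delta$ is good. In that case $I_\delta=2^{e-(N-m)}$. Now $e$ and $N-m$ are the multiplicities of $\delta$ in the discrete parts of the families through $\varphi$ and $\varphi'$. So $2^{-b}\prod I_\delta$ is the power of $2$ in \eqref{HII} for $\varphi'$.
\end{proof}

\section{The Main Theorem}\label{section main}
We now work with the following data.
\begin{itemize}
\item $\pi$ is the Langlands quotient of \eqref{standard}, and it is unitary. We suppose that $l\geq1$, since the tempered case is known.
\item $\varphi_1=\bigoplus_{s_i=1/2}\delta_i$. As $\pi$ is hermitian, the uniqueness of Langlands data gives $\varphi_1\simeq\varphi_1^*$. The integer $d$ of \S\ref{section measures} is then the number of factors in \eqref{P}.
\item For $x$ in a distinguished torus $\Lambda$, $\sigma(x)$ is the unique constituent of $\sigma_x$ with $m(\pi_0,\sigma(x))=1$.
\item $\mu_\pi$ is the sum, over the distinguished tori, of the images under $x\mapsto\sigma(x)$ of the limits in Proposition \ref{limit}. It is carried by the set $\Sigma(\pi)$ of the introduction.
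\end{itemize}

The representation $\tau(s)$ is irreducible, because the $s_i$ differ by less than $1$ \cite{Zel}. So $I_s$ and $I'_s$ are the standard modules of $\pi$ and $\pi^\vee\simeq\bar\pi$, and $\langle f,\cM(s)f'\rangle$ descends to the canonical pairing between them. We fix the isomorphism $\pi^\vee\simeq\bar\pi$ so that this pairing is the inner product $(\cdot,\cdot)_\pi$.

For $f\in I_s$, $f'\in I'_s$ and small $u>0$, put $\lambda_i=s_i-u$ and
\[
\Psi_u(h)=\langle I_\lambda(h)f,\cM(\lambda)f'\rangle\qquad(h\in H).
\]
This is a Schwartz function by Lemma \ref{rational}.

\begin{theorem}\label{main theorem}
For every $\sigma\in\Sigma(\pi)$, the limit
\[
\omega_\sigma(f,f')=\lim_{u\to0^+}\frac{\tr\sigma^\vee(\Psi_u)}{u^dL(u,\varphi_1^\vee\otimes\varphi_\sigma)}
\]
exists. It descends to a nonzero positive semidefinite $H$-invariant hermitian form on $\pi$, whose Hilbert completion is $\sigma$. We have
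\[
(\cdot,\cdot)_\pi=\int_{\Sigma(\pi)}\omega_\sigma\,d\mu_\pi(\sigma),\qquad
\pi|_H\simeq\int_{\Sigma(\pi)}^\oplus\sigma\,d\mu_\pi(\sigma).
\]
\end{theorem}
\begin{proof}
Apply \eqref{Plancherel} to $\Psi_u$. The trace $\tr\sigma_x^\vee(\Psi_u)$ is the sum of $\beta(f,f',v,v')$ over dual bases of the vectors of a fixed level. If $\Lambda$ is not distinguished, then $\alpha$ vanishes for imaginary parameters, hence identically, and $\Lambda$ does not contribute.

Let $\Lambda$ be distinguished and $x_0\in\Lambda$. By Theorem \ref{divisor}, for $(u,x)$ near $(0,x_0)$,
\begin{equation}\label{trace}
\tr\sigma_x^\vee(\Psi_u)=u^dL(u,\varphi_1^\vee\otimes\varphi_x)\,g(u,x)\,\langle Zf,Z'f'\rangle.
\end{equation}
Here the function $g$ and the maps $Z,Z'$ are regular and nonzero at $(0,x_0)$. By \eqref{no boundary}, the image of $Z$ is $\sigma(x)$ and that of $Z'$ is $\sigma(x)^\vee$. So only $\sigma(x)$ contributes to the trace, and
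\[
\omega_{\sigma(x)}(f,f')=g(0,x)\langle Zf,Z'f'\rangle,
\]
with $Z,Z'$ evaluated at $(s,x)$. This form is nonzero. Since $\Lambda$ is compact, the limit defining it is uniform in $x$. Proposition \ref{limit} now gives
\[
\langle f,\cM(s)f'\rangle=\lim_{u\to0^+}\Psi_u(1)=\int\omega_\sigma(f,f')\,d\mu_\pi(\sigma).
\]

Let $T_\sigma(f,f')$ be the operator $g(0,x)\,Zf\otimes Z'f'$ on $\sigma=\sigma(x)$. It has rank at most one, and $\tr(\sigma(h)T_\sigma(f,f'))=\omega_\sigma(I_s(h)f,f')$. Therefore
\begin{equation}\label{Stieltjes}
\langle I_s(h)f,\cM(s)f'\rangle=\int\tr\big(\sigma(h)T_\sigma(f,f')\big)\,d\mu_\pi(\sigma)\qquad(h\in H).
\end{equation}
The group $H$ is of type I. So the von Neumann algebra that it generates on $\int^\oplus\sigma\,d\mu_\pi$ consists of all decomposable operators \cite[\S8.6]{Dix}. Hence the function \eqref{Stieltjes} determines $T_\sigma(f,f')$ almost everywhere. If this function is positive definite, then $T_\sigma(f,f')\geq0$ almost everywhere.

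If $f$ or $f'$ maps to zero in the Langlands quotient, it follows that $\omega_\sigma(f,f')=0$ almost everywhere. If $f$ and $f'$ map to a vector and its conjugate, it follows that $\omega_\sigma(f,f')\geq0$ almost everywhere. Both statements extend to all of $\Sigma(\pi)$, by continuity in $x$ and Proposition \ref{limit}. Thus $\omega_\sigma$ is a positive semidefinite form on $\pi$. Its kernel is that of $Z$, so its completion is $\sigma$.

We obtain an isometric $H$-map $\pi\to\int^\oplus\sigma\,d\mu_\pi$. Its image is a closed invariant subspace, hence the direct integral over a measurable subset. This subset has full measure, since every $\omega_\sigma$ is nonzero and the smooth vectors of $\pi$ have countable dimension.
\end{proof}

If all $s_i<1/2$, then $\varphi_1=0$ and $\mu_\pi$ is the Plancherel measure on the distinguished families. In general, a discrete series $\sigma$ of $H$ is a direct summand of $\pi|_H$ if and only if it lies in $\Sigma(\pi)$. Its mass is then its formal degree times $\lim u^dL(u,\varphi_1^\vee\otimes\varphi_\sigma)$.

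\begin{remark}
The theorem shows that $\pi|_H$ is tempered. Conversely, let $\pi$ be a unitary Langlands quotient with arbitrary exponents and tempered restriction. Suppose that the size $r$ of $\delta_1$ is at most $w$, as is automatic when $V$ and $W$ have the same Witt index. The smooth coefficients of $\pi$ are $O(\Xi^H)$ on $H$ by \cite{CHH}. The Jacquet module of $\pi$ along $P_r$ has the exponent $-s_1$, and evaluating on the powers of $z_r$ gives $s_1\leq1/2$.
\end{remark}

\section{Applications to Representations of Arthur Type}\label{section applications}
\subsection{Parameters of Saito--Kurokawa type}
Consider an Arthur parameter $\varphi_A=(\varphi_1\boxtimes S_2)\oplus\varphi_0$ of $G$, with $\varphi_1$ and $\varphi_0$ tempered and $k=\dim\varphi_1\geq1$. Then $\varphi_1\in\Phi_k$, so $\varphi_1^\flat=\varphi_1$. Let $\tau$ be the tempered representation of $\GL_k(E)$ with parameter $\varphi_1$. The L-packet attached to $\varphi_A$ consists of the Langlands quotients $\pi$ of $\tau_{1/2}\rtimes\pi_0$, with $\pi_0$ in the packet of $\varphi_0$. They belong to the Arthur packet, and so are unitary (see \cite{Mok} and the references in \cite[\S2]{GGP20}).

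Let $\Phi(\pi)$ be the set of $\varphi'\in\Phi_{n-k}$ for which the packet of $\varphi_1\oplus\varphi'$ contains a representation $\sigma(\varphi')$ of $H$ with $m(\pi_0,\sigma(\varphi'))=1$. By Fact \ref{GGP}(2), this representation is unique. For $\sigma=\sigma(\varphi')$ put
\[
\omega^\natural_{\varphi'}(f,f')=\lim_{u\to0^+}\left|\frac{\gamma(u,\varphi_1^\vee\otimes\varphi_\sigma)}{\gamma(2u,\As^\epsilon\varphi_1)}\right|\tr\sigma^\vee(\Psi_u).
\]

\begin{corollary}\label{Arthur}
We have
\[
\pi|_H\simeq\int^\oplus_{\Phi(\pi)}\sigma(\varphi')\,d\mu_{n-k}(\varphi'),\qquad
(\cdot,\cdot)_\pi=\int_{\Phi(\pi)}\omega^\natural_{\varphi'}\,d\mu_{n-k}(\varphi').
\]
As $\pi$ runs over the L-packet of $\varphi_A$ on all relevant pure inner forms, the sets $\Phi(\pi)$ partition $\Phi_{n-k}$.
\end{corollary}
\begin{proof}
Combine Theorem \ref{main theorem} with Proposition \ref{gamma limit}. The last assertion is Fact \ref{GGP}(2).
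\end{proof}

After a twist by a character, $\Phi_{n-k}$ is the set of tempered parameters of a unitary group in $n-k$ variables, and $\mu_{n-k}$ is its Plancherel measure.

\begin{example}
Let $n=2$ and $k=1$, so that $\varphi_1$ is a conjugate-symplectic character $\chi$. The set $\Phi_1$ is discrete, so $\pi|_H$ is a discrete sum of representations with parameters $\chi\oplus\chi'$. For $\chi'=\chi$, the representation $\sigma(\chi')$ is a constituent of a reducible unitary principal series. It has Plancherel measure zero for $H$, but it is an atom of $\mu_\pi$ when $\chi\in\Phi(\pi)$.

In arbitrary rank, let $V=\HH^k$ and $\varphi_0=0$. Then $\cS(\pi_0)$ is the Gelfand--Graev representation of $H$. So $\pi|_H$ is the direct integral, over all $\varphi'\in\Phi_{k-1}$, of the generic representations with parameters $\varphi_1\oplus\varphi'$.
\end{example}

\subsection{Induction from general linear groups}
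Let $\theta$ be an irreducible unitary representation of $\GL_r(E)$, $r\geq1$. Let $\theta^{(j)}$ be its highest nonzero derivative, and put $\theta^-=(\theta^{(j)})_{1/2}$. By \cite{Ber}, $\theta^-$ is irreducible and unitary, and the restriction of $\theta$ to the mirabolic subgroup is the unitary completion of $(\Phi^+)^{j-1}\Psi^+(\theta^{(j)})$. If $\theta$ is a product of Speh representations, then $\theta^-$ is obtained by lowering each Arthur $\SL_2$-block by one.

For $\pi$ as in \S\ref{section main}, let $\Sigma_j(\pi)$ be the set of irreducible tempered representations $\sigma$ of $H_j=\rU(W\oplus\HH^j)$ with $\varphi_1^\flat\subset\varphi_\sigma$ and $m(\pi_0,\sigma)=1$. We give it the measure $d\sigma$ defined by Proposition \ref{limit}. Let $B_j\subset H_j$ be the Bessel subgroup with reductive part $G$.

\begin{corollary}\label{Speh}
For every $j\geq1$, the unitary induction of $\pi\otimes\xi$ decomposes as
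\[
L^2(B_j\backslash H_j,\pi\otimes\xi)\simeq\int^\oplus_{\Sigma_j(\pi)}\sigma\,d\sigma.
\]
For $\theta$ and $j$ as above, the unitary representation $\theta\rtimes\pi$ of $\rU(V\oplus\HH^r)$ satisfies
\[
(\theta\rtimes\pi)|_{H_r}\simeq\int^\oplus_{\Sigma_j(\pi)}\theta^-\rtimes\sigma\,d\sigma.
\]
\end{corollary}
\begin{proof}
The open orbit in the proof of Lemma \ref{Mackey} has full measure. Mackey's restriction theorem and unitary induction in stages therefore give
\begin{equation}\label{unitary Mackey}
(\theta\rtimes\pi)|_{H_r}\simeq\theta^-\rtimes L^2(B_j\backslash H_j,\pi\otimes\xi).
\end{equation}

First take for $\theta$ a general unitary twist $\rho$ of a supercuspidal representation of $\GL_j(E)$. Then $\rho\rtimes\pi_0$ is irreducible, and $\rho\rtimes\pi$ is a quotient of the standard module $\tau(s)\rtimes(\rho\rtimes\pi_0)$. Being semisimple, it is the Langlands quotient. Theorem \ref{main theorem}, Fact \ref{GGP}(3) and \eqref{unitary Mackey} now give the first formula. The second follows from the first and \eqref{unitary Mackey}, since unitary induction commutes with direct integrals.
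\end{proof}

\end{document}
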